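\documentclass[runningheads]{llncs}
\usepackage{amsmath,amssymb}
\let\doendproof\endproof
\renewcommand\endproof{~\hfill\qed\doendproof}
\newcommand{\myparagraph}[1]{\smallskip\noindent\textbf{#1}}
\newcommand{\step}[1]{\smallskip\noindent\textsf{#1}}
\newcommand{\Net}{\mathcal{N}}

\begin{document}
\title{Rectilinear Planarity Testing of All Plane Graphs in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
A plane graph is \emph{rectilinear planar} if it can be drawn, with its given embedding, so that every edge is a single axis-parallel segment. Didimo, Kaufmann, Liotta, and Ortali tested this property in linear time for series-parallel graphs and asked for the complexity of the general case. We give a deterministic $O(n)$-time algorithm that tests any $n$-vertex plane graph and constructs a rectilinear representation if there is one. The best bound implied by earlier work is $O(n\log n)$. We also compute a bend-minimum orthogonal representation in $O((b+1)n)$ time, where $b$ is its number of bends. Both results rest on a linear-time algorithm for feasible flows in planar networks of small total capacity, which also finds perfect matchings in planar bipartite graphs in linear time.
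\end{abstract}

\section{Introduction}\label{se:intro}

In a \emph{planar orthogonal drawing}, vertices are points, edges are chains of horizontal and vertical segments, and no two edges cross. Only \emph{4-graphs}, the graphs of maximum degree at most four, have such drawings. A \emph{plane} graph is a planar graph with a prescribed embedding and external face. It is \emph{rectilinear planar} if some orthogonal drawing respects this embedding and has no bends.

When the embedding is free, deciding whether bends can be avoided is NP-complete~\cite{GT}. For plane graphs, Tamassia~\cite{Tam} reduced bend minimization to a planar minimum-cost flow problem. This problem has been solved in $O(n^{1.5})$ time~\cite{CK}, and more recently in $n^{1+o(1)}$ deterministic time~\cite{Brand} and $n\log^{O(1)}n$ expected time~\cite{Dong}. For rectilinear planarity testing the bound usually quoted is $O(n\log^3 n)$, from the maximum flow algorithm of Borradaile et al.~\cite{BKMNW}. Since all supplies and demands are prescribed, one can instead use the reduction of Miller and Naor~\cite{MN} to shortest paths with negative lengths. Together with an algorithm of Karczmarz~\cite{Kar} this gives $O(n\log n)$ time, the best bound we know of.

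Linear time has been reached for three families of plane graphs: those of maximum degree three~\cite{RNN}, outerplanar graphs~\cite{Fra}, and two-terminal series-parallel graphs. The last result is due to Didimo, Kaufmann, Liotta, and Ortali~\cite{DKLO}, who later extended it to bend minimization~\cite{DKLO2}. In~\cite{DKLO} they ask whether the linear bound holds for partial 2-trees, and what the complexity is for arbitrary plane 4-graphs.

\smallskip We settle both questions. We prove the following.

\smallskip\noindent $(i)$ Rectilinear planarity of any plane graph can be tested in $O(n)$ time, and a rectilinear representation can be found within the same bound (Theorem~\ref{th:main}).

\smallskip\noindent $(ii)$ More generally, a feasible flow in a planar network can be found in time linear in the number of arcs plus the total capacity (Theorem~\ref{th:flow}). This also gives linear-time algorithms for drawings with a bounded bend budget on each edge, for upward planarity testing of plane digraphs, and for perfect matching in planar bipartite graphs (Corollary~\ref{co:apps}).

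\smallskip\noindent $(iii)$ A bend-minimum orthogonal representation of a plane 4-graph can be computed in $O((b+1)n)$ time, where $b$ is its number of bends (Theorem~\ref{th:bends}).

\smallskip Section~\ref{se:preli} translates the problem into one about distances in a dual graph. Section~\ref{se:compress} shows how to compress these distances. Section~\ref{se:alg} proves $(i)$ and $(ii)$, Section~\ref{se:bends} proves $(iii)$, and Section~\ref{se:open} discusses what remains open. One proof, which adapts a known algorithm, is deferred to the Appendix.

Our approach builds on work on planar shortest paths. Replacing a subgraph by the distances between its boundary vertices is the method of Fakcharoenphol and Rao~\cite{FR}. Closest to Section~\ref{se:compress} are the papers of Abboud et al.~\cite{AGMW} and Chang et al.~\cite{CGMW}, which compress such distances in unweighted undirected planar graphs. They cope with large faces through a special decomposition, and the construction in~\cite{CGMW} takes $O(n\log^4 n)$ time. Our main new ingredient, Lemma~\ref{le:core}, shows that the distance matrices of an ordinary division are already compressible, whatever the face sizes. The compressed instance can then be built in linear time and handed to a near-linear algorithm for general digraphs~\cite{BNW,HJS,Li}.

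\section{Preliminaries}\label{se:preli}

All our algorithms are deterministic and run on a word RAM with words of logarithmic size. Input numbers fit in a word.

\myparagraph{Plane Networks.} A \emph{plane network} is a connected plane directed multigraph whose nodes have integer \emph{demands} that sum to zero. Each arc $a$ either is \emph{free} or has integer bounds $\mathrm{low}(a)\le\mathrm{up}(a)$. A \emph{flow} assigns an integer to every arc. It is \emph{admissible} if it respects the bounds, and \emph{feasible} if, in addition, the net inflow of every node equals its demand. The \emph{size} of the network is its number of arcs plus the sum of $\mathrm{up}(a)-\mathrm{low}(a)$ over the arcs that are not free.

\myparagraph{Orthogonal Representations.} An \emph{orthogonal representation} records the angles and the bends of an orthogonal drawing, and it is \emph{rectilinear} if there are no bends. Connected components can be represented independently, since each can be shrunk into the face that contains it. So let $G$ be a connected plane 4-graph with at least one edge.

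Tamassia's network $\Net(G)$ has a node of demand $-4$ for every vertex. It has a node for every face $f$, of demand $2\deg(f)-4$ if $f$ is internal and $2\deg(f)+4$ if $f$ is external, where $\deg(f)$ is the length of the boundary walk. Every angle at a vertex $v$ in a face $f$ gives an arc from $v$ to $f$ with bounds $[1,4]$. This is a plane network of size $O(n)$, and its feasible flows are the rectilinear representations of $G$. To allow bends one adds, for every edge $e$, a \emph{bend arc} between the faces on the two sides of $e$, where a flow of $y$ stands for $|y|$ bends on $e$. The network remains plane. A representation with $b$ bends can be turned into a drawing in $O(n+b)$ time. These facts are from~\cite{Tam}.

\myparagraph{Potentials.} We consider plane graphs in which every edge $uv$ consists of two \emph{darts} $u\to v$ and $v\to u$ with integer lengths $\ell$, possibly negative. The \emph{width} of an edge is the sum of its two lengths. The graph is \emph{thin} if every width is $0$ or $1$.

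A \emph{potential} is an integer function $p$ on the vertices such that every \emph{reduced length} $\ell(u\to v)+p(u)-p(v)$ is nonnegative. We use the same term for arbitrary digraphs. A potential exists if and only if there is no negative cycle. In a thin graph, all reduced lengths with respect to a potential are $0$ or $1$.

\begin{lemma}[after Miller and Naor~\cite{MN}]\label{le:dual}
Finding a feasible flow in a plane network of size $N$, or showing that there is none, reduces in $O(N)$ time to the same task for a potential in a simple thin plane graph with $O(N)$ edges.
\end{lemma}
\begin{proof}
Route the demands along a spanning tree, ignoring the bounds, and call the result $x^0$. The flows that meet the demands differ from $x^0$ by circulations. Hence they are exactly the flows
\[
x(a)=x^0(a)+p(\mathrm{right}(a))-p(\mathrm{left}(a)),
\]
where $p$ is an integer function on the faces. Let $D$ be the dual graph without the duals of the free arcs. Give length $\mathrm{up}(a)-x^0(a)$ to the dart that crosses $a$ from left to right, and length $x^0(a)-\mathrm{low}(a)$ to its reverse. Then $x$ is admissible if and only if $p$ is a potential of $D$.

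Finally, replace each edge of width $\omega$ by a path of $\omega+3$ edges of width $0$ or $1$, with the same total length in each direction. The path imposes the same constraint on its ends as the edge did, and the graph becomes simple and thin.
\end{proof}

The first near-linear algorithm for negative lengths in general digraphs was randomized~\cite{BNW}. We use the deterministic one of Haeupler, Jiang, and Saranurak, which computes single-source distances or reports a negative cycle in $O(m\log^8 n\log(nW))$ time for integer lengths in $[-W,W]$. Li~\cite{Li} obtained such an algorithm independently. Adding a source joined to all vertices gives the form we need.

\begin{lemma}[\cite{HJS}]\label{le:sssp}
Let $H$ be a digraph with $m$ arcs, no isolated vertices, and integer lengths, where $m$ and the absolute values of the lengths are at most $N^{O(1)}$. In $O(m\log^9N)$ time one can compute a potential of $H$ or report that none exists.
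\end{lemma}

\myparagraph{Divisions.} Let $D$ be a connected simple plane graph with $N$ edges. Add edges, in linear time, to obtain a simple triangulation $D^+$. Given a set $B$ of edges of $D^+$, a \emph{block} is a maximal set of triangles connected across edges not in $B$. A \emph{piece} is a connected component of the graph formed by the edges of $D$ that are not in $B$ and lie in one block. The \emph{terminals} of a piece are its vertices incident to an edge of $B$. Any other vertex of a piece has all its edges of $D$ in that piece.

\begin{lemma}\label{le:division}
There is a constant $r_0$ such that, for $r_0\le r\le N$, one can compute in $O(N)$ time a set $B$ of $O(N/\sqrt r)$ edges with the following properties.
$(a)$~Every block has $O(r)$ triangles, so every piece has $O(r)$ edges.
$(b)$~Every piece has $O(\sqrt r)$ terminals. They lie on $O(1)$ of its faces, which are also computed.
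$(c)$~The numbers of terminals of all pieces sum to $O(N/\sqrt r)$.
\end{lemma}
\begin{proof}
Klein, Mozes, and Sommer~\cite{KMS} cover the edges of $D^+$, in $O(N)$ time, by $O(N/r)$ subgraphs called \emph{regions}, each with at most $r$ vertices. A face of a region that is not a face of $D^+$ is a \emph{hole}. Each region has $O(1)$ holes, with $O(\sqrt r)$ vertices on them, and an edge of two regions lies on a hole of both. Let $B$ be the set of edges that lie on holes. By planarity, $|B|=O(N/\sqrt r)$.

An edge outside $B$ belongs to a single region, and its two triangles are faces of that region. Hence a block with more than one triangle consists of faces of one region $R$. This proves $(a)$.

Let $v$ be a terminal of a piece $P$ in this block. Turn around $v$, starting at an edge of $P$, up to the first edge $e\in B$. This edge belongs to $R$, so it lies on a hole of $R$. The face of $P$ that contains $e$ is incident to $v$ and contains this hole. This proves $(b)$.

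Finally, $j\ge1$ edges of $B$ at a vertex divide its triangles into $j$ sectors, and distinct pieces through the vertex use distinct sectors. So the sum in $(c)$ is at most $2|B|$, and the turns above take $O(N)$ time in total.
\end{proof}

\section{Compressing Distances in Thin Plane Graphs}\label{se:compress}

The algorithm works as follows. It divides the thin graph of Lemma~\ref{le:dual} into pieces of polylogarithmic size and finds a potential for each piece. It then replaces each piece by a digraph, generally not planar, with the same distances between the terminals. This shrinks the graph by a polylogarithmic factor, which pays for one call to Lemma~\ref{le:sssp}.

This section constructs the replacement. Throughout, $P$ is a connected thin plane graph with $m\ge1$ edges and no negative cycle, and $d$ is its distance function. It has $k\ge1$ terminals, which lie on $h$ faces. Section~\ref{sse:level} orders the terminals, Section~\ref{sse:core} shows that their distance matrix has few nonzero second differences, and Section~\ref{sse:emulator} turns such a matrix into a small digraph.

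\subsection{Level Sets}\label{sse:level}

For a vertex set $X$, let $\delta(X)$ be the set of edges with exactly one end in $X$. We say that $X$ \emph{separates} two vertices if it contains exactly one of them. We call $X$ a \emph{bond set} if each of $X$ and its complement is empty or induces a connected subgraph. The next lemma is the familiar connectivity of Voronoi cells.

\begin{lemma}\label{le:level}
For all vertices $x,y$ and every integer $\theta$, the sets
\[
\{v: d(x,v)-d(y,v)\le\theta\}\quad\text{and}\quad\{v: d(v,x)-d(v,y)\le\theta\}
\]
are bond sets. The boundary walk of a face enters a bond set at most once and leaves it at most once.
\end{lemma}
\begin{proof}
If $u$ lies on a shortest path from $x$ to $v$, then $d(x,u)=d(x,v)-d(u,v)$ and $d(y,u)\ge d(y,v)-d(u,v)$. So if the first set contains $v$, it contains a path from $x$ to $v$. In the same way, every vertex of the complement is joined to $y$ within the complement. For the second set, reverse all darts. The last statement holds because a nonempty cut $\delta(X)$ of a bond set is dual to a simple cycle.
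\end{proof}

List the terminals as $t_1,\dots,t_k$, face by face, following each boundary walk and skipping repetitions. Put $c=3h$. Lemma~\ref{le:level} gives
\begin{equation}\label{eq:c}
\text{every bond set separates at most $c$ of the pairs $t_j,t_{j+1}$.}
\end{equation}

\subsection{The Core of the Distance Matrix}\label{sse:core}

Let $M(i,j)=d(t_i,t_j)$. For $1\le i,j<k$, the \emph{cell} $(i,j)$ consists of the four entries in rows $i,i+1$ and columns $j,j+1$. As in~\cite{GGK}, the \emph{core} of $M$ is the set of cells with
\[
M(i,j)+M(i+1,j+1)\ne M(i+1,j)+M(i,j+1).
\]
We are interested in $k\approx\sqrt m$, where the trivial bound $k^2$ on the core saves nothing. The next lemma gives $O(m^{5/6})$ in this case, for constant $h$.

\begin{lemma}\label{le:core}
The core of $M$ has at most $(c+2)^2\,k\,m^{1/3}$ cells.
\end{lemma}
\begin{proof}
Put $q=m^{1/3}$ and $w=m^{2/3}/k$. Call a vertex set $X$ \emph{narrow} if $|\delta(X)|\le w$, and \emph{wide} otherwise. For $1\le i<k$ and integer $\theta$, define
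\[
g_i(v)=d(t_{i+1},v)-d(t_i,v),\qquad X_{i,\theta}=\{v:g_i(v)\le\theta\}.
\]
Cell $(i,j)$ is in the core if and only if $g_i(t_j)\ne g_i(t_{j+1})$, that is, if and only if some $X_{i,\theta}$ separates $t_j$ and $t_{j+1}$.

We partition the terminals into classes, for the analysis only. Start with a single class and with $Z=\emptyset$. As long as some narrow set $X$ divides a class into two parts with at least $q$ terminals each, split that class accordingly and add to $Z$ one end of every edge of $\delta(X)$. There are at most $k/q$ splits, so $|Z|\le wk/q$. Every path between terminals of different classes meets $Z$. Each core cell $(i,j)$ falls under at least one of the following cases.

\smallskip\noindent{\bf Case 1:} A wide set $X_{i,\theta}$ separates $t_j$ and $t_{j+1}$.
Fix an edge $uv$ and let $\gamma_i=d(t_i,u)-d(t_i,v)$. The edge belongs to $\delta(X_{i,\theta})$ for exactly $|g_i(u)-g_i(v)|=|\gamma_{i+1}-\gamma_i|$ values of $\theta$. All $\gamma_i$ lie in $[-\ell(u\to v),\ell(v\to u)]$, an interval of length at most one. By Lemma~\ref{le:level} and~\eqref{eq:c}, the sequence $\gamma_1,\dots,\gamma_k$ therefore changes at most $c$ times, each time by one. Summing over the edges gives
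\[
\sum_{i,\theta}|\delta(X_{i,\theta})|\le cm .
\]
So $X_{i,\theta}$ is wide for at most $cm/w$ pairs $(i,\theta)$. By~\eqref{eq:c}, each pair accounts for at most $c$ cells. This case has at most $c^2m/w$ cells.

\smallskip\noindent{\bf Case 2:} One of $t_j,t_{j+1}$ is not in the class of $t_i$.
Say that a vertex $x$ \emph{serves} the entry $(i',j')$ if $M(i',j')=d(t_{i'},x)+d(x,t_{j'})$. In this case some $x\in Z$ serves an entry of the cell. It does not serve all four, because then the cell would not be in the core.

Fix $x$. In row $i'$, it serves the entries whose column terminal lies in
\[
\{v: d(x,v)-d(t_{i'},v)\le -d(t_{i'},x)\},
\]
which is a bond set by Lemma~\ref{le:level}. So the row has at most $c$ pairs of adjacent entries of which exactly one is served. The same holds for every column. This gives at most $2ck$ such pairs, each contained in at most two cells. This case has at most $4ck|Z|\le 4cwk^2/q$ cells.

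\smallskip\noindent{\bf Case 3:} Both $t_j$ and $t_{j+1}$ are in the class $Y$ of $t_i$, and a narrow set $X_{i,\theta}$ separates them.
Fix $i$. Since $Y$ cannot be split, every narrow $X_{i,\theta}$ satisfies $|Y\cap X_{i,\theta}|<q$ or $|Y\setminus X_{i,\theta}|<q$. The sets $Y\cap X_{i,\theta}$ of size less than $q$ are nested, so their union has size less than $q$. The same is true of the sets $Y\setminus X_{i,\theta}$ of size less than $q$. One of $t_j,t_{j+1}$ lies in one of these two unions, which leaves at most $4q$ values of $j$. This case has at most $4qk$ cells.

\smallskip The three bounds add up to $(c^2+4c+4)\,k\,m^{1/3}$.
\end{proof}

\subsection{Emulators}\label{sse:emulator}

To compute $M$ we use the multiple-source shortest path algorithm of Eisenstat and Klein~\cite{EK}. Since we allow darts of length zero and need distances between different faces, the Appendix gives a full proof.

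\begin{lemma}[after Eisenstat and Klein~\cite{EK}]\label{le:mssp}
Given a potential of $P$ and the $h$ faces, the matrix $M$ can be computed in $O(hm+k^2)$ time.
\end{lemma}

An \emph{emulator} of $P$ is a digraph with integer lengths and no negative cycle that contains the terminals and in which the distance from $t_i$ to $t_j$ is $M(i,j)$, for all $i,j$. The construction below is a variant of the one of Chang et al.~\cite{CGMW} for unit-Monge matrices. It uses only the size of the core.

\begin{theorem}\label{th:emulator}
Let $h=O(1)$. Given a potential of $P$ and the $h$ faces, an emulator of $P$ with $O(k\,m^{1/3}\log 2k)$ arcs can be computed in $O(m+k^2)$ time. Each of its lengths is an entry of $M$ or a difference of two entries.
\end{theorem}
\begin{proof}
Compute $M$ by Lemma~\ref{le:mssp} and list its core, which has $K=O(km^{1/3})$ cells by Lemma~\ref{le:core}. Take a balanced binary tree whose leaves are the rows in order, and identify each node with its interval $I$ of rows. For a node $I$, cut the sequence of columns between $j$ and $j+1$ whenever there is a core cell $(i,j)$ with $i,i+1\in I$. Call the resulting intervals of columns the \emph{strips} of $I$. If $j$ and $j'$ lie in one strip of $I$, then $M(i,j)-M(i,j')$ is the same for all $i\in I$. A leaf has a single strip, and each strip of a node is contained in a strip of either child.

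The emulator has the terminals and a vertex $(I,J)$ for every node $I$ and strip $J$ of $I$. It has three kinds of arcs:

\smallskip\noindent -- from $t_i$ to the only vertex of the leaf $\{i\}$, of length $M(i,1)$;

\smallskip\noindent -- from $(I',J')$ to $(I,J)$, whenever $I'$ is a child of $I$ and $J\subseteq J'$, of length $M(i,\min J)-M(i,\min J')$ for any $i\in I'$;

\smallskip\noindent -- from $(I,J)$ to $t_j$, whenever $I$ is the root and $j\in J$, of length $M(i,j)-M(i,\min J)$ for any $i$.

\smallskip By induction, a path from $t_i$ to $(I,J)$ that meets no further terminal has $i\in I$ and length $M(i,\min J)$. Hence every path from $t_i$ to $t_j$ without inner terminals has length $M(i,j)$. Such a path is obtained by always choosing the strip that contains $j$. Every cycle meets a terminal, and $M$ satisfies the triangle inequality and has zero diagonal. So the digraph is an emulator.

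Each level of the tree has at most $k+K$ strips, and every vertex has at most two incoming arcs. The strips are found by merging sorted lists from the leaves upward. The size, and the time spent after listing the core, are $O((k+K)\log 2k)=O(km^{1/3}\log 2k)$. This is $O(m+(k\log 2k)^{3/2})=O(m+k^2)$.
\end{proof}

\section{Rectilinear Planarity Testing Algorithm}\label{se:alg}

Let $D$ be a connected simple thin plane graph with $N$ edges. If $N$ is below a suitable constant, we use the Bellman--Ford algorithm. Otherwise, by \emph{the pieces of $D$} we mean those of Lemma~\ref{le:division} for $r=\lceil\log^{66}N\rceil$.

\begin{lemma}\label{le:glue}
Let $\mathcal P$ be a set of pieces of $D$, each given with a potential.

\noindent$(a)$ Emulators for the pieces in $\mathcal P$, with $O(N/\log^{10}N)$ arcs in total, can be computed in $O(N)$ time.

\noindent$(b)$ Let $D'$ be a subgraph of $D$ that contains these pieces, and let $H$ be obtained from $D'$ by replacing them with their emulators. Then $D'$ has a potential if and only if $H$ has one. A potential of $H$ yields one of $D'$ in $O(N)$ time.
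\end{lemma}
\begin{proof}
A piece without terminals is all of $D$, and then there is nothing to do. So let each piece $P$ have $m_P$ edges and $k_P\ge1$ terminals.

$(a)$ By Lemma~\ref{le:division}, $k_P=O(\sqrt r)$ and $\sum k_P=O(N/\sqrt r)$. Theorem~\ref{th:emulator} therefore takes $O(\sum(m_P+k_P^2))=O(N)$ time and produces $O(Nr^{-1/6}\log r)=O(N/\log^{10}N)$ arcs.

$(b)$ A negative cycle of $H$ is not contained in one emulator. So it consists of darts of $D'$ and of paths between terminals inside emulators. Replacing each such path by a shortest path in its piece gives a negative closed walk in $D'$.

Conversely, let $\pi$ be a potential of $H$. On each $P\in\mathcal P$ define
\[
p(v)=\min\{\pi(t)+d_P(t,v): t\text{ is a terminal of }P\}.
\]
This is a potential of $P$. It agrees with $\pi$ on the terminals, because $\pi(t')\le\pi(t)+d_P(t,t')$. Pieces meet the rest of $D'$ only in terminals, so these functions and $\pi$ together form a potential of $D'$.

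To compute $p$, let $\varphi$ be the given potential of $P$. Then $p-\varphi$ is the distance from the terminals under the reduced lengths, when terminal $t$ starts with the label $\pi(t)-\varphi(t)$. The reduced lengths are $0$ or $1$, so the inequality above shows that these labels differ by at most $m_P$. Dijkstra's algorithm with $O(m_P)$ buckets takes $O(m_P)$ time.
\end{proof}

\begin{theorem}\label{th:flow}
In $O(N)$ time one can find a potential of a simple thin plane graph with $N$ edges, or a feasible flow in a plane network of size $N$, or report that none exists.
\end{theorem}
\begin{proof}
By Lemma~\ref{le:dual} it suffices to find a potential, and we may assume that the graph $D$ is connected.

\step{Normalization.} Take a rooted spanning tree, and let $p_0(v)$ be the length of the tree path from the root to $v$. Replace each length $\ell(u\to v)$ by $\ell(u\to v)+p_0(u)-p_0(v)$. This shifts all potentials by $p_0$, and the darts of tree edges now have length $0$ or $1$. A dart of length less than $-N$ closes a negative cycle with the tree, and if there is one we stop. Otherwise all lengths lie in $[-N,N+1]$. We normalize in this way every graph that we process, in time linear in its own size.

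\step{Reduction to the pieces.} Compute the pieces of $D$. If one of them has no potential, neither has $D$. Otherwise, given their potentials, apply Lemma~\ref{le:glue} to all the pieces, with $D'=D$. The digraph $H$ consists of the emulators and of the edges of $D$ in $B$. It has $O(N/\log^{10}N)$ arcs, with lengths of absolute value $O(N^2)$, so Lemma~\ref{le:sssp} handles it in $O(N)$ time. Thus $O(N)$ time reduces the problem for $D$ to the same problem for edge-disjoint connected subgraphs with $O(\log^{66}N)$ edges each.

\step{Small pieces.} Apply the reduction once more, to each piece with its own number of edges in place of $N$. This takes $O(N)$ time in total. It leaves edge-disjoint subgraphs with at most $\rho=O((\log\log N)^{66})$ edges each. After normalization and renumbering of its vertices, such a subgraph is described by $O(\rho\log\rho)=o(\log N)$ bits, and its description is computed in time linear in its size. We solve all $N^{o(1)}$ possible instances in advance by the Bellman--Ford algorithm, in $o(N)$ time, and store the answers in a table. Each subgraph then costs one lookup and the time to copy the answer.
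\end{proof}

\begin{theorem}\label{th:main}
Whether an $n$-vertex plane graph $G$ is rectilinear planar can be decided in $O(n)$ time. If it is, a rectilinear representation of $G$ can be computed in $O(n)$ time.
\end{theorem}
\begin{proof}
Reject $G$ if it has a vertex of degree more than four. Otherwise, apply Theorem~\ref{th:flow} to $\Net(G')$ for every connected component $G'$ that has an edge. These networks have total size $O(n)$, and their feasible flows are the rectilinear representations of the components.
\end{proof}

\begin{corollary}\label{co:apps}
$(a)$ Let every edge $e$ of an $n$-vertex plane 4-graph have a budget $\beta(e)\in\{0,1,\dots\}\cup\{\infty\}$, and let $S$ be the sum of the finite budgets. In $O(n+S)$ time one can decide whether some embedding-preserving orthogonal drawing has at most $\beta(e)$ bends on every edge $e$.

\noindent$(b)$ In $O(n)$ time one can decide whether a connected $n$-vertex plane digraph has an embedding-preserving upward planar drawing.

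\noindent$(c)$ In $O(n)$ time one can find a perfect matching of an $n$-vertex planar bipartite graph, or report that none exists.
\end{corollary}
\begin{proof}
In each case we apply Theorem~\ref{th:flow} to the components of a network, rejecting if the demands of a component do not sum to zero.

For $(a)$, give the bend arc of $e$ the bounds $[-\beta(e),\beta(e)]$, or make it free if $\beta(e)=\infty$.

For $(b)$, we use the characterization of Bertolazzi et al.~\cite{BDLM}. The digraph must be acyclic, and the incoming edges of each vertex must be consecutive. Let $2a_f$ be the number of angles of a face $f$ whose two edges are both incoming or both outgoing. The drawing then exists if and only if every source and every sink can be assigned to an incident face so that $f$ receives $a_f-1$ vertices if it is internal and $a_f+1$ if it is external. This is a plane flow problem with $O(n)$ arcs, all with bounds $[0,1]$.

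For $(c)$, embed the graph, give the two color classes the demands $-1$ and $1$, and direct the edges from the first class to the second, with bounds $[0,1]$.
\end{proof}

\section{Drawings with Few Bends}\label{se:bends}

On a negative instance, Theorem~\ref{th:flow} returns no flow from which to start minimizing bends. We now show how to obtain one. The \emph{defect} of a flow at a node is the absolute difference between its net inflow and the demand. The defect of the flow is the sum over all nodes.

\begin{lemma}\label{le:defect}
Let $G$ be a connected $n$-vertex plane 4-graph, and let $\mu$ be the least defect of an admissible flow in $\Net(G)$. An admissible flow of defect at most $2\mu$ can be computed in $O((\mu+1)n)$ time.
\end{lemma}
\begin{proof}
Let $x^0$ and $D$ be the flow and the thin graph that Lemma~\ref{le:dual} builds for $\Net(G)$. The graph $D$ is connected and has $N=O(n)$ edges. Compute $D^+$, its blocks, and the pieces as in Section~\ref{se:alg}.

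\step{An equivalent network.} Let $\Net^+$ be the network dual to $D^+$, with all demands zero. An edge of $D$ gives an arc with bounds $[-\ell',\ell]$, where $\ell$ and $\ell'$ are the lengths of the darts that cross the arc from left to right and from right to left. The other edges give free arcs. A node of $\Net(G)$ thus becomes a set of nodes connected by free arcs, and an arc of $\Net(G)$ becomes a bundle of arcs, which we orient like it.

Summing an admissible flow of $\Net^+$ over each bundle and adding $x^0$ gives an admissible flow of $\Net(G)$ of no larger defect. Conversely, an admissible flow $x$ of $\Net(G)$ gives one of $\Net^+$ of the same defect: split $x-x^0$ within the bundles, and use the free arcs to gather the net inflow of each set in one node. So we may work in $\Net^+$.

Order its nodes as $v_1,\dots,v_\nu$ so that each block is consecutive and every suffix induces a connected subnetwork. Such an order is obtained by growing a connected set, one block after another, and reversing the sequence. For $0\le i<\nu$, an \emph{$i$-flow} is an admissible flow that meets the demands of $v_1,\dots,v_i$.

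\step{Algorithm.} We proceed in rounds. In each round, find the largest $i$ for which an $i$-flow $x$ exists. If $i=\nu-1$, return $x$, which then meets all current demands. Otherwise, move the demand of $v_{i+1}$ by one unit toward the net inflow of $x$ at $v_{i+1}$, and change the demand of $v_\nu$ by the opposite amount.

\step{Number of rounds.} Let $\Phi$ be the minimum, over admissible flows, of the total defect at $v_1,\dots,v_{\nu-1}$ for the current demands. Initially $\Phi\le\mu$. We show that every round but the last decreases $\Phi$.

Among the flows that attain $\Phi$, let $y$ minimize $\sum_a|x(a)-y(a)|$. Decompose $x-y$ into unit cycles and unit paths that agree with it in sign on every arc, where the paths lead from nodes at which $x-y$ has negative net inflow to nodes at which it has positive net inflow. Adding any subset of them to $y$ gives an admissible flow.

Suppose that $y$ misses the demand of some $v_j$ with $j\le i$. Then one of the paths has $v_j$ as an end. Adding this path to $y$ lowers the defect at $v_j$ by one, raises at most one other defect by one, and brings $y$ closer to $x$. This contradicts the choice of $y$, so $y$ is an $i$-flow.

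Now add the paths and cycles to $y$ one at a time. All intermediate flows are $i$-flows, and each step changes the net inflow of $v_{i+1}$ by at most one. Since there is no $(i+1)$-flow, the net inflows of $x$ and $y$ at $v_{i+1}$ lie strictly on the same side of its demand. Hence the round lowers the defect of $y$ at $v_{i+1}$, and $\Phi$ decreases. There are thus at most $\mu+1$ rounds, and the returned flow has defect at most $2\mu$ for the original demands.

\step{Time per round.} Recompute the lengths of $D$ from $\Net^+$ and the current demands, as in Lemma~\ref{le:dual}. The widths do not change, so no subdivision is needed. The lengths stay polynomial in $n$, because $\mu=O(n)$.

Let $D_i$ consist of the edges of $D$ that bound one of the triangles $v_1,\dots,v_i$. An $i$-flow exists if and only if $D_i$ has a potential. Indeed, since the suffix $v_{i+1},\dots,v_\nu$ is connected, an $i$-flow can be changed on the arcs inside it, ignoring their bounds, so as to meet all demands. The corresponding function $p$ of Lemma~\ref{le:dual} is a potential of $D_i$. Conversely, a potential of $D_i$, extended arbitrarily, gives a flow that meets all demands and can violate bounds only inside the suffix. Resetting those arcs to admissible values gives an $i$-flow.

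Apply Theorem~\ref{th:flow} to every piece, and Lemma~\ref{le:glue}$(a)$ to those that have a potential. This takes $O(N)$ time. Each $D_i$ consists of the pieces of some complete blocks, some edges of $B$, and $O(r)$ edges of one further block. If one of these pieces has no potential, neither has $D_i$. Otherwise, Lemmas~\ref{le:glue}$(b)$ and~\ref{le:sssp} decide whether $D_i$ has one in $O((N/\log^{10}N+r)\log^9N)=O(N/\log N)$ time. Binary search therefore finds the largest $i$ in $O(N)$ time, and one application of Theorem~\ref{th:flow} to $D_i$ gives $x$.
\end{proof}

\begin{theorem}\label{th:bends}
A bend-minimum orthogonal representation of an $n$-vertex plane 4-graph $G$ can be computed in $O((b+1)n)$ time, where $b$ is its number of bends.
\end{theorem}
\begin{proof}
We may assume that $G$ is connected. Dropping the bend arcs from an optimal representation leaves an admissible flow of $\Net(G)$ of defect at most $2b$. So Lemma~\ref{le:defect} gives an admissible flow of defect at most $4b$, that is, of total excess at most $2b$.

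Now add each bend arc as two opposite uncapacitated arcs of cost one, and give cost zero to all other arcs. The bend-minimum representations are the feasible flows of minimum cost~\cite{Tam}. All residual arcs of our flow have nonnegative cost. Hence the successive shortest path algorithm~\cite{AMO} can start from it, and it reaches an optimum after at most $2b$ augmentations. Each augmentation needs one shortest path computation with nonnegative reduced costs in a planar digraph, which takes $O(n)$ time~\cite{HKRS}.
\end{proof}

\section{Conclusions and Open Problems}\label{se:open}

In the fixed embedding setting, rectilinear planarity can be tested in optimal time with no restriction on the graph. Three questions remain.

\smallskip\noindent\textsf{OP1.} Can bends be minimized in $O(n)$ time for every plane 4-graph? We have not settled this. Theorem~\ref{th:bends} is linear only for bounded $b$, and for large $b$ the algorithms of~\cite{Brand,Dong} are faster.

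\smallskip\noindent\textsf{OP2.} Is there a practical linear-time test? Unlike the algorithm of~\cite{DKLO}, ours has very large constants, mostly because of Lemma~\ref{le:sssp}.

\smallskip\noindent\textsf{OP3.} Can the dependence on the capacities be removed from Theorem~\ref{th:flow}, or at least the dependence on the budgets from Corollary~\ref{co:apps}$(a)$?

\appendix
\section{Additional Material for Section~\ref{se:compress}}

\subsection*{Proof of Lemma~\ref{le:mssp}}

The algorithm is that of Eisenstat and Klein~\cite{EK}. We analyze it through the perturbation of Erickson, Fox, and Lkhamsuren~\cite{EFL}.

\step{Reduction to slacks.} Pass to the reduced lengths, which are $0$ or $1$. The original distances are recovered from the potential. Contract every strongly connected component of the darts of length zero, and delete the loops. This preserves distances, and vertices on a common face remain on a common face. In the resulting plane multigraph $Q$, every edge has width one and every cycle has positive length. If $Q$ has no edge, all distances are zero. Otherwise we treat the $h$ faces one at a time. Let $f_0$ be one of them, and let $s_0,s_1,\dots,s_L=s_0$ be its boundary walk, with $f_0$ on the right.

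The \emph{slack} of a dart for a source $s$ is
\[
\sigma_s(u\to v)=d(s,u)+\ell(u\to v)-d(s,v)\in\{0,1\}.
\]
By Lemma~\ref{le:level}, each slack changes at most twice as $s$ runs through $s_0,\dots,s_L$. We show below how to maintain a table of all slacks during this run in $O(m)$ total time.

This suffices. Cut an Euler tour of a fixed spanning tree at the first visits to the terminals. For each of the resulting dart-disjoint walks, maintain the sum of $\ell-\sigma_s$, at constant cost per change of the table. This sum is the difference between the distances from $s$ to the two ends of the walk. When $s$ first reaches a terminal, prefix sums and $d(s,s)=0$ give its row of $M$ in $O(k)$ time.

\step{Perturbation.} Choose integers $z$ on the darts, with opposite values on opposite darts, so that the boundary of every face other than $f_0$, traversed with the face on its left, has $z$-sum one. They can be assigned from the leaves to the root $f_0$ of a dual spanning tree. A simple cycle with $f_0$ on its right then has $z$-sum equal to the number of faces on its left.

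We use the lengths $\ell+\varepsilon z$, for an infinitesimal $\varepsilon>0$. Shortest paths are now unique. Indeed, two distinct shortest paths with the same ends would contain internally disjoint subpaths with the same ends and the same length, and these would form a simple cycle of $z$-sum zero. The shortest path tree from $s_0$ is found in $O(m)$ time: compute the unperturbed distances, and then minimize $z$ in the acyclic graph of the darts of slack zero. A perturbed slack has the form $\sigma+\varepsilon\zeta$. We store only its \emph{integer part} $\sigma\in\{0,1\}$.

\step{One phase.} Phase $i$ moves the source from $s=s_i$ to $s'=s_{i+1}$. Place a vertex $o$ in $f_0$ and join it to $s$ and $s'$ by two \emph{spokes}, which can be used only away from $o$. With the boundary edge $ss'$, they cut a triangle $\tau_i$ off $f_0$. This triangle lies to the left of $o\to s'$. The spoke $o\to s$ has length zero. The spoke $o\to s'$ has a variable length $\lambda$, initially the perturbed distance from $s$ to $s'$.

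We lower $\lambda$ while maintaining a shortest path tree $T$ rooted at $o$ and the slacks for the source $o$. We also maintain the dual spanning tree $T^*$, rooted at $f_0$, that is formed by the edges outside $T$. Both trees are stored by parent darts. A \emph{pivot} on a dart $x\to y$ of perturbed slack zero makes it the parent dart of $y$.

The first pivot is on $o\to s'$. From then on, the descendants of $s'$ are \emph{red} and the other vertices of $Q$ are \emph{blue}. A dart from a red to a blue vertex is \emph{active}. By cut-cycle duality, the edges of the active darts form the path of $T^*$ from $\tau_i$ to $f_0$, and we order them along this path. Lowering $\lambda$ lowers the slacks of the active darts equally, raises those of their reverses, and changes no other slack. We repeatedly lower $\lambda$ until an active dart has slack zero, and we pivot on it. This turns the subtree of its head red. The phase ends when $s$ turns red. Then $T-o$ is the shortest path tree from $s'$, and we delete $o$. Inserting and deleting $o$ take constant time.

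\step{Performing a pivot.} For a dart $a=x\to y$ that is active or is the first pivot, let $C_a$ be its fundamental cycle in $T$, oriented along $a$. It leaves $o$ toward $s'$ and returns from $s$. The faces on its left form the subtree of $T^*$ below $a$. This subtree contains $\tau_i$, and its root is the face $f$ to the left of $a$.

Let $u$ be the old parent of $y$, and let $g$ and $g'$ be the faces to the left and to the right of $y\to u$. Since $C_a$ traverses $y\to u$, the face $g$ is in the subtree and $g'$ is not. To update $T^*$, we \emph{reverse} the parent pointers on the path from $g$ to $f$, and we attach $g$ to $g'$ through the edge $uy$.

\step{Finding the next pivot.} Let $A(a)$ be the number of faces to the left of $C_a$. It increases strictly along the active darts. The coefficient of $\varepsilon$ in the slack of an active dart $a$ is that of $\lambda$ plus the $z$-sum of the path $C_a-o$. By the choice of $z$, it equals $A(a)-t$, where $t$ is the same for all active darts.

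Hence the next pivot is on the first active dart with integer part zero. If there is none, it is on the first active dart, and the integer part of $\lambda$ drops by one. In that case we \emph{flip} the table entries of all active darts and of their reverses.

The search does not have to restart after a pivot. If the phase continues, then $y\to u$ is active and has perturbed slack exactly one. The active darts before it have a negative coefficient of $\varepsilon$, so their integer part is one. The search therefore resumes at $g'$. A dart that the search has passed stays behind the search position until it is flipped or its pointer is reversed, and one of these happens by the end of the phase. So the total time is linear in $m$ plus the numbers of flips, reversals, and pivots.

\step{Counting flips.} The red set only grows during a phase, so the flips of an edge in that phase all go in one direction. Each flip is therefore a difference between $\sigma_{s_i}$ and $\sigma_{s_{i+1}}$. It follows that every edge is flipped at most twice in total.

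\step{Counting pivots.} For a vertex $v$, the unique shortest paths to $v$ form a spanning tree $S_v$ of $Q$. Suppose that phase $i$ pivots on a dart $x\to y$ of $Q$. Then the shortest path from $s_{i+1}$ to $y$ ends with this dart, and the one from $s_i$ does not. So step $i$ of the boundary walk enters the component of $x$ in $S_y-xy$. This component is a bond set, so by Lemma~\ref{le:level} this happens for at most one $i$. Including the first pivot of each phase, there are at most $2m+L=O(m)$ pivots.

\step{Counting reversals.} Draw all $L$ spokes at once, one to each corner of $f_0$. For a vertex $v$, the two spokes of phase $i$ and the path of $S_v$ between $s_i$ and $s_{i+1}$ form a cycle. Let $\Omega_i(v)$ be the open side of this cycle that contains $\tau_i$. Contracting $S_v$ turns the spokes into $L$ parallel edges, and it turns these sides into the $L$ faces between them. So $\Omega_0(v),\dots,\Omega_{L-1}(v)$ are pairwise disjoint.

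Let an edge $e$ be reversed by a pivot on $a=x\to y$ in phase $i$. It lies on the path of $T^*$ from $g$ to $g'$, so it belongs to the fundamental cut of $uy$ in $T$. Thus one end $v$ of $e$ is in the subtree of $y$, and it turns red in this pivot. The tree $T$ contains the shortest path from $s_i$ to $v$ before the pivot, and the one from $s_{i+1}$ to $v$ after it. These paths first meet at $y$. Hence $\Omega_i(v)$ is the left side of $C_a$, which contains the interior of $e$. By disjointness, the pair $(e,v)$ determines $i$, and $v$ turns red only once in phase $i$. So every edge is reversed at most twice in total.

\smallskip Each of the $h$ faces thus costs $O(m)$ time, and the $k$ rows cost $O(k^2)$ time altogether.\hfill\qed

\end{document}
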